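\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\sg}{\varepsilon}
\newcommand{\e}{\mathsf e}
\newcommand{\E}{\mathrm E}
\newcommand{\bd}{\mathrm{BD}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{A maximum principle and everywhere regularity for planar problems on $\bd$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact maximum principle for the strain in three classical planar problems on $\bd$: plane strain plasticity with saturating hardening, its incompressible limit, and the bending of plates. The structural hypothesis is that the stress--strain curve is concave. It follows that all generalised minima are everywhere of class $C^{1,\alpha}$, up to and including the ellipticity $a=3$ of the area integrand, with an exponential bound of Finn's type. The threshold is sharp: for every $a>3$ there is an analytic radial integrand with a minimiser that jumps. However degenerate the integrand is at infinity, each component of the singular set reaches the boundary.
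\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A material that supports only bounded shear stresses has an energy that grows linearly in the shear strain. Its displacements are therefore sought in $\bd$, the space of integrable maps whose symmetric gradient $\sg(u)=\frac12(\nabla u+\nabla u^\top)$ is a finite measure, then written $\E u$; see \cite{FS,Temam}. By \textsc{Ornstein}'s theorem \cite{Ornstein}, the energy does not control the full gradient. The basic regularity question is whether the strain of a minimiser can concentrate.

For functionals $\int g(|\nabla u|)\,\mathrm dx$ one has a decisive tool: a function of $|\nabla u|$ is a subsolution of an elliptic equation. This underlies the everywhere regularity theory for radial integrands \cite{Uhlenbeck,Bildhauer}, and for the area integrand there is \textsc{Finn}'s exponential gradient bound \cite{Finn}. The computation breaks down when $\nabla u$ is replaced by $\sg(u)$. \textsc{Gmeineder} \cite[Secs.~1.2, 1.3]{G} singles out the lack of maximum principles and of full regularity for radial integrands as differences between $\bd$ and $\mathrm{BV}$. We show that in the plane both are available for the classical models of plasticity, once the strain is combined with a second quantity such as the rotation.

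\subsection{Aim and scope}
Let $\Omega\subset\R^2$ be open and bounded. Throughout, $g\in C^2([0,\infty))$ satisfies
\begin{equation}\label{G}\tag{G}
g(0)=g'(0)=0,\qquad g''>0\ \text{is non-increasing},\qquad \ell:=\lim_{t\to\infty}g'(t)<\infty .
\end{equation}
Thus the stress--strain curve $g'$ is increasing, concave and bounded. With $z^D=z-\frac12(\operatorname{tr}z)I$, we consider $\int f(\sg(u))\,\mathrm dx$ in three settings.
\begin{itemize}
\item[(H)] \emph{Hencky-type plasticity:} $f(z)=\frac\kappa2(\operatorname{tr}z)^2+g(|z^D|)$ with $\kappa>0$, and $\di u\in L^2_\loc$.
\item[(S)] \emph{Solenoidal fields:} $f(z)=g(|z|)$, and $\di u=0$.
\item[(P)] \emph{Plates:} $f(z)=g(|z|)$, and $\curl u:=\partial_1u_2-\partial_2u_1=0$. Locally $u=\nabla\psi$, and the functional is $\int g(|\nabla^2\psi|)\,\mathrm dx$.
\end{itemize}
A map $u\in\bd_\loc(\Omega)$ is \emph{admissible} if it satisfies the respective side condition. Decomposing $\E u=\mathscr Eu\,\mathscr L^2+\E^su$ into absolutely continuous and singular parts, we set
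\[
\overline F[u;U]=\int_Uf(\mathscr Eu)\,\mathrm dx+\ell\,|\E^su|(U).
\]
An admissible $u$ is a \emph{local generalised minimiser} if $\overline F[u;U]\le\overline F[w;U]$ for all open $U\Subset\Omega$ and all admissible $w$ with $\operatorname{spt}(w-u)\Subset U$. Every solution of the relaxed Dirichlet problem has this property. The \emph{singular set} $\Sigma_u$ is the complement in $\Omega$ of the largest open set on which $u$ is of class $C^1$.

We treat the three settings together by means of the notation
\[
\begin{array}{c|ccc}
 & \e(u)&\omega(u)&k\\ \hline
\text{(H)}&\sg(u)^D&\curl u/\sqrt2&1/(2\kappa)\\
\text{(S)}&\sg(u)&\curl u/\sqrt2&0\\
\text{(P)}&\sg(u)&\di u&0
\end{array}
\]

\subsection{The maximum principle}
Define
\begin{equation}\label{Gamma}
\Gamma(t)=\int_0^t\sqrt{\bigl(1+kg''(s)\bigr)\Bigl(1-\frac{sg''(s)}{g'(s)}\Bigr)}\,\mathrm ds .
\end{equation}
By \eqref{G} we have $tg''(t)\to0$, so $\Gamma'$ is bounded and tends to $1$ at infinity.

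\begin{theorem}[Maximum principle]\label{T1}
Assume \eqref{G}, and let $u$ be a local generalised minimiser in {\rm(H)}, {\rm(S)} or {\rm(P)}. Let $U\Subset\Omega$ be open, and suppose that $\E u$ is given by a bounded function in a neighbourhood of $\partial U$. Then $u$ is of class $C^{1,\alpha}$ in a neighbourhood of $\overline U$ for all $0<\alpha<1$, and
\begin{equation}\label{MP}
\max_{\overline U}\bigl(|\omega(u)|+\Gamma(|\e(u)|)\bigr)=\max_{\partial U}\bigl(|\omega(u)|+\Gamma(|\e(u)|)\bigr).
\end{equation}
\end{theorem}

For the area integrand $g(t)=\sqrt{1+t^2}-1$ and $k=0$ one finds $\Gamma=g$. In (S) and (P), the quantities that attain their maxima on the boundary are then
\[
\tfrac1{\sqrt2}|\curl u|+\sqrt{1+|\sg(u)|^2}\qquad\text{and}\qquad|\Delta\psi|+\sqrt{1+|\nabla^2\psi|^2}.
\]
The theorem needs no quantitative lower bound on $g''$. It shows that singularities cannot be enclosed by regular material; see Corollary~\ref{C1}.

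\subsection{Everywhere $C^{1,\alpha}$-regularity of minima}
Under \eqref{G}, the usual condition of $a$-ellipticity for $g(|\cdot|)$, where $a>1$, amounts to
\begin{equation}\label{ell}
g''(t)\ge\lambda(1+t)^{-a}\qquad\text{for some }\lambda>0 .
\end{equation}
The area integrand has $a=3$.

For general $a$-elliptic integrands on $\bd$, it is proved in \cite{G} that generalised minima are partially regular and belong to $W^{1,1}_\loc$ if $a<1+\frac2n$. If $n=2$ and $a<2$, their singular sets have dimension zero. \textsc{Beck, Eitler \& Gmeineder} \cite{BEG} obtained $W^{1,1}_\loc$-regularity of locally bounded minima for $a\le3$. Everywhere regularity in the plane is due to \textsc{Frehse \& Seregin} \cite{FrS} for logarithmic hardening, which corresponds to $a=1$. Their method loses powers of the ellipticity ratio. At linear growth, \textsc{Beck, Gmeineder \& Sch\"affner} \cite{BGS} reach $a<\frac43$ with it, for general integrands on $\mathrm{BV}$. The maximum principle involves no such loss.

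\begin{theorem}[Everywhere regularity]\label{T2}
Assume \eqref{G} and
\begin{equation}\label{crit}
\int_0^\infty\sqrt{t\,g''(t)}\,\mathrm dt=\infty .
\end{equation}
Then every local generalised minimiser $u$ in {\rm(H)}, {\rm(S)} or {\rm(P)} belongs to $C^{1,\alpha}_\loc(\Omega;\R^2)$ for all $0<\alpha<1$, and it is smooth if $f$ is. This applies in particular if \eqref{ell} holds with $1<a\le3$. In that case, for $B(x_0,4r)\Subset\Omega$ and $m=1+r^{-2}\overline F[u;B(x_0,4r)]$,
\begin{equation}\label{Finn}
\sup_{B(x_0,r)}|\e(u)|\le\begin{cases}c\,m^{2/(3-a)}&\text{if }a<3,\\ \exp(c\,m)&\text{if }a=3,\end{cases}
\end{equation}
with $c=c(g,k,a,\lambda)$.
\end{theorem}

No boundedness or uniqueness of $u$ is assumed. Immediately above $a=3$, even continuity fails. Let $g_a$ be determined by $g_a(0)=0$ and
\begin{equation}\label{ga}
g_a'(t)=\rho\quad\Longleftrightarrow\quad t=\rho\,(1-\rho^2)^{-1/(a-1)} .
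\end{equation}
Then $g_3$ is the area integrand. Each $g_a(|\cdot|)$ is analytic, and $g_a$ satisfies \eqref{G} and \eqref{ell}.

\begin{theorem}[Sharpness]\label{T3}
Let $a>3$ and $g=g_a$. In each of {\rm(H)}, {\rm(S)} and {\rm(P)} there is a bounded local generalised minimiser on a square which jumps across an interior line segment.
\end{theorem}

For scalar problems on $\mathrm{BV}$ with $a>3$, jumps were recently constructed by \textsc{Gmeineder} \cite{G26} with non-radial integrands. Non-Lipschitz scalar minima for radial integrands are due to \textsc{De Filippis} \cite{DF}.

\subsection{Organisation of the paper}
Section~\ref{S2} collects background facts, and Section~\ref{S3} discusses examples and what is not covered. Section~\ref{S4} proves the maximum principle for smooth solutions. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{S5}, and Theorem~\ref{T3} in Section~\ref{S6}. The appendix contains a lemma on power series.

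\section{Preliminaries}\label{S2}

\subsection{Notation and background}
Matrices carry the Frobenius product, $(\nabla v)_{ij}=\partial_jv_i$, and divergences are taken row-wise. We write $B_r=B(0,r)$ and $J=\bigl(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\bigr)$, and sum over repeated coordinate indices. Rigid deformations are the maps $x\mapsto cJx+b$. We use the following classical facts.
\begin{itemize}
\item[(F1)] For compactly supported $v\in\bd(\R^2)$ one has $\|v\|_{L^2}\le c|\E v|(\R^2)$. On a disc the same holds after subtracting a rigid deformation. Bounded sets of $\bd$ are precompact in $L^1_\loc$. See \cite{Temam}.
\item[(F2)] For open $U$, the functional $\overline F[\,\cdot\,;U]$ is lower semicontinuous for $L^1$-convergence. Mollifications $u_j$ of $u$ satisfy $\limsup\overline F[u_j;U]\le\overline F[u;\overline U]$ for $U\Subset\Omega$. See \cite{Temam}.
\item[(F3)] If $\nabla\pi=-\di\tau$ in $B_3$ and $\pi$ has mean zero, then $\|\pi\|_{L^2}\le c\|\tau\|_{L^2}$. This is Ne\v cas' inequality.
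\item[(F4)] Suppose that $g(|\cdot|)$ is replaced by a smooth uniformly convex function with bounded Hessian. Then planar $W^{1,2}$-minimisers are smooth in the interior. For our $f$, solutions in $C^{1,\alpha_0}\cap W^{2,2}$ are locally $C^{1,\alpha}$ for all $\alpha<1$, and smooth if $f$ is; this is linear theory for the differentiated system. See \cite{Giaquinta}, and \cite{GM} for systems of Stokes type. Setting (P) is of Stokes type for $Ju$.
\end{itemize}

\subsection{Regular laws}
We call $\rho\in C^\infty([0,\infty))$ a \emph{regular law} if $\rho(0)=0$, $\inf\rho'>0$, and
\[
\rho(t)-t\rho'(t)=\chi(t)^2
\]
for a smooth non-decreasing $\chi\ge0$ that vanishes near $0$. Such a $\rho$ is concave and linear near $0$, and $\rho'(t)\le\rho(t)/t\le\rho'(0)$.

Replace $g'$ by a regular law. For a smooth admissible $v$ put $t=|\e(v)|$ and $\tau=\frac{\rho(t)}t\e(v)$. The Euler--Lagrange system reads
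\begin{equation}\label{EL}
\di\sigma=0,\qquad
\begin{cases}\sigma=\tau+\pi I,\quad\di v=2k\pi&\text{in (H), (S)},\\ \sigma=\tau+\pi J&\text{in (P)},\end{cases}
\end{equation}
with a scalar function $\pi$. Set $Q=\langle\partial_l\tau,\partial_l\e(v)\rangle$. Then
\begin{equation}\label{Qle}
Q\le Q+2k|\nabla\pi|^2=\langle\partial_l\sigma,\partial_l\nabla v\rangle .
\end{equation}
The derivative of $\e\mapsto\tau$ has eigenvalues $\rho'(t)$ and $\rho(t)/t$. Moreover $|\nabla\pi|=|\di\tau|$ and $|\nabla^2v|\le c|\nabla\sg(v)|$ pointwise. Hence
\begin{equation}\label{pw}
\rho'(t)|\nabla t|^2\le Q,\qquad\rho'(t)|\nabla^2v|^2\le cQ,\qquad|\nabla\sigma|^2\le c\,\frac{\rho(t)}t\,Q,
\end{equation}
where $c$ depends only on $k$ and an upper bound for $\rho'(0)$.

\section{Examples and limitations}\label{S3}

The model profiles of \cite[Sec.~3]{G}, given by $g''(t)=(1+t^2)^{-a/2}$, satisfy \eqref{G}. Theorem~\ref{T2} applies to them for $1<a\le3$. It also covers profiles with $g''(t)\simeq t^{-3}\log^{-2}t$ at infinity. Rapidly saturating laws such as $g'(t)=\tanh t$ are covered by Theorem~\ref{T1}.

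In \eqref{ga}, the function $t$ of $\rho$ is odd and analytic on $(-1,1)$, with non-negative Taylor coefficients. Hence $g_a'$ is concave, $\ell=1$, and $g_a''(t)\simeq(1-\rho^2)^{a/(a-1)}\simeq(1+t)^{-a}$, as claimed above.

We make no assertion in dimensions $n\ge3$, for non-monotone $g''$, or for perfect plasticity, where $g''$ vanishes on a half-line. The functional $\int g(|\sg(u)|)\,\mathrm dx$ \emph{without} a side condition, whose growth is linear in the volume change as well, is not covered either. The obstruction is explained in Section~\ref{S41}.

\section{The maximum principle for smooth solutions}\label{S4}

\subsection{Strategy and obstructions}\label{S41}
In the plane, each of our systems is locally a scalar equation of fourth order. For a concave law its linearised symbol is a multiple of
\[
|\xi|^4-q^2\langle S\xi,\xi\rangle^2=\langle(I+qS)\xi,\xi\rangle\,\langle(I-qS)\xi,\xi\rangle,
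\]
with $0\le q<1$ and a symmetric matrix $S$ of operator norm at most one. Each factor turns out to act on a \emph{function} of $\nabla v$, namely on one of $\Gamma\pm\omega$. Concavity also gives the remaining terms the right sign. For $\int g(|\sg(u)|)\,\mathrm dx$ without a side condition, the corresponding symbol is a sum of two squares instead of a difference, and this argument is not available.

The two functions play the role of Riemann invariants. The argument is thus related in spirit to invariant regions for parabolic systems \cite{CCS} and to the slip line relations of Hencky and Geiringer \cite{Hill}. Different maximum principles, for planar finite elasticity, were found by \textsc{Bauman, Owen \& Phillips} \cite{BOP}. The reduction of (H) to (S) in Step~1 below is a nonlinear form of the shift of compliances known from planar linear elasticity \cite{CLM}.

\begin{proposition}\label{P}
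Let $\rho$ be a regular law, and define $\Gamma$ by \eqref{Gamma} with $\rho$ in place of $g'$. Let $v$ be a smooth admissible solution of \eqref{EL} in an open set $G$, and let $D\Subset G$ be open. Then $|\omega(v)|+\Gamma(|\e(v)|)$ attains its maximum over $\overline D$ on $\partial D$.
\end{proposition}

\subsection{Proof in the settings (H) and (S)}
\emph{Step 1. A first order system.} On $\{t>0\}$ we write, with $p=\sqrt2\pi$ and a locally defined angle $\beta$,
\[
\sqrt2\,\nabla v=kpI+\omega J+tR,\qquad\sqrt2\,\sigma=pI+\rho R,\qquad
R=\begin{pmatrix}\cos\beta&\sin\beta\\ \sin\beta&-\cos\beta\end{pmatrix}.
\]
The cofactor matrix $kpI+\omega J-tR$ of $\sqrt2\nabla v$ is divergence free, and so is $\sigma$. With $s=t+k\rho(t)$ this gives
\begin{equation}\label{sys}
\nabla p=-\di(\rho R),\qquad J\nabla\omega=\di(sR).
\end{equation}
Let $S=JR=\mathrm dR/\mathrm d\beta$. This matrix is symmetric, with $S^2=I$ and $SJ=-JS=R$. The field $b=J\nabla\beta$ is divergence free, and \eqref{sys} becomes
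\begin{equation}\label{sys2}
J\nabla p=S(\rho b-\nabla\rho),\qquad\nabla\omega=S(sb-\nabla s).
\end{equation}

\emph{Step 2. The identity.} We regard functions of $t$ as functions of $s$ and denote $\mathrm d/\mathrm ds$ by a dot. Put
\[
\mu=\frac\rho s,\qquad q=\frac\chi{\sqrt{\rho(1+k\rho')}},\qquad z=\rho q=\chi\sqrt{\frac\rho{1+k\rho'}} .
\]
Since $\dot\rho=\rho'/(1+k\rho')$, we have
\[
\dot\Gamma=q,\qquad\mu(1-q^2)=\dot\rho>0 .
\]
In particular $0\le q<1$. Also $\dot z\ge0$, because $\chi$ and $\rho$ are non-decreasing and $\rho'$ is non-increasing.

Let $P=\omega+\Gamma$. By \eqref{sys2}, $\nabla P=sSb+(qI-S)\nabla s$. Therefore
\begin{align*}
\mu(I+qS)\nabla P&=\rho Sb+\rho qb-\mu(1-q^2)S\nabla s=J\nabla p+zb,\\
sb&=S\nabla P+(I-qS)\nabla s .
\end{align*}
The divergence of the first line is $\dot z\langle\nabla s,b\rangle$. Inserting the second line, we obtain
\begin{equation}\label{key}
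\di\bigl(\mu(I+qS)\nabla P\bigr)-\frac{\dot z}s\langle S\nabla s,\nabla P\rangle=\frac{\dot z}s\bigl\langle(I-qS)\nabla s,\nabla s\bigr\rangle\ge0 .
\end{equation}

\emph{Step 3. Conclusion.} Near $\{t=0\}$ we have $q=z=\Gamma=0$, and $\mu$ is constant. There \eqref{sys} still holds, as $\rho R=\mu sR$ is smooth, and it shows that $\omega$ is harmonic. So \eqref{key} holds throughout $G$, with smooth, locally uniformly elliptic coefficients. By the weak maximum principle \cite[Thm.~3.1]{GT}, $\omega+\Gamma$ attains its maximum on $\partial D$.

Let $N=\operatorname{diag}(1,-1)$. The reflection $v\mapsto Nv(N\,\cdot)$ preserves \eqref{EL} and reverses the sign of $\omega$. Hence the same holds for $-\omega+\Gamma$. \qed

\subsection{Proof in the setting (P)}
\emph{Step 1. The identity.} Locally $v=\nabla\psi$, so that $\omega=\Delta\psi$ and $t=|\nabla^2\psi|$. Put $S=\nabla^2\psi/t$, $\mu=\rho/t$ and $q=\chi/\sqrt\rho=\Gamma'$. Then $0\le q<1$ and
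\begin{equation}\label{qprime}
\mu'=-\frac{\mu q^2}t,\qquad q'\ge-\frac{q\rho'}{2\rho}=-\frac{q(1-q^2)}{2t}.
\end{equation}
The inequality holds because $\chi'\ge0$. On $\{t>0\}$, expanding the equation $\partial_{ij}(\mu\psi_{ij})=0$ and the expression $\Delta(t^2)$ yields
\begin{align*}
\Delta\omega-q^2\langle S,\nabla^2t\rangle&=\frac{2q^2}t\langle\nabla t,\nabla\omega\rangle-\Bigl(\frac{q^2(1+q^2)}t-2qq'\Bigr)\langle S\nabla t,\nabla t\rangle,\\
\Delta t-\langle S,\nabla^2\omega\rangle&=\frac1t\bigl(|\nabla^3\psi|^2-|\nabla t|^2\bigr).
\end{align*}
We add $q$ times the second line to the first. For $P=\omega+\Gamma(t)$ this gives
\begin{equation}\label{key2}
\begin{split}
\langle I-qS,\nabla^2P\rangle={}&\frac qt\Bigl(|\nabla^3\psi|^2-|\nabla t|^2+2q\langle\nabla t,\nabla\omega\rangle-q(1+q^2)\langle S\nabla t,\nabla t\rangle\Bigr)\\
&+q'\langle(I+qS)\nabla t,\nabla t\rangle .
\end{split}
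\end{equation}

\emph{Step 2. The sign.} At a given point choose axes with $S=\operatorname{diag}(s_1,s_2)$. Put $b_i=1+qs_i>0$ and $d=(s_1-s_2)^2\le2$. Then $\partial_iP=b_1\psi_{i11}+b_2\psi_{i22}$.

Suppose first that $\nabla P=0$ at this point. Then $\psi_{i11}=b_2\xi_i$ and $\psi_{i22}=-b_1\xi_i$ for some $\xi\in\R^2$, so that
\[
\nabla t=(s_1-s_2)\xi,\qquad\nabla\omega=-q\nabla t,\qquad
|\nabla^3\psi|^2=(b_2^2+3b_1^2)\xi_1^2+(b_1^2+3b_2^2)\xi_2^2 .
\]
Using $q^2d=(b_1-b_2)^2$, we find that the right-hand side of \eqref{key2} equals
\[
\Bigl[\frac qt\Bigl(4+\frac{2q\omega}t-(1+q^2)d\Bigr)+q'd\Bigr](b_1\xi_1^2+b_2\xi_2^2).
\]
By \eqref{qprime} and $d\le2$, the square bracket is at least $\frac qt(1-q^2+2q\omega/t)$.

In general, changing $\psi_{111}$ and $\psi_{222}$ by $O(|\nabla P|)$ produces a tensor of the form just considered. The right-hand side of \eqref{key2} is a quadratic form in $\nabla^3\psi$ with locally bounded coefficients. Hence
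\[
\langle I-qS,\nabla^2P\rangle\ge-C|\nabla P|\qquad\text{locally in }\ O=\{1-q^2+2q\omega/t>0\}.
\]
Near $\{t=0\}$ we have $q=0$, we read $qS$ and $q\omega/t$ as zero, and $P=\omega$ is harmonic. So the inequality holds there too. The open set $O$ contains $\{\omega\ge0\}$.

\emph{Step 3. Conclusion.} Suppose that $|\omega|+\Gamma$ attains its maximum over $\overline D$ at $x_0\in D$. Replacing $v$ by $-v$ if necessary, we may assume $\omega(x_0)\ge0$. Then $P$ has a local maximum at $x_0\in O$. By the strong maximum principle \cite[Thm.~3.5]{GT}, $P$ is constant near $x_0$. The set of maximum points of $|\omega|+\Gamma$ is therefore open and closed in $D$, and so its closure meets $\partial D$. \qed

\section{Generalised minima and the proofs of Theorems~\ref{T1} and \ref{T2}}\label{S5}

Let $u$ be a local generalised minimiser, and let $G\Subset\Omega$ be a smooth open set. Constants $c$ depend only on $g$ and $k$, and on $a,\lambda$ when \eqref{ell} is assumed. Constants $C$ may depend on anything except the index $j$.

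\subsection{Viscosity approximations}
Let $u_j$ be mollifications of $u$; they are admissible. Choose $\delta_j\in(0,1)$ with $\delta_j\to0$ and $\delta_j\int_G|\sg(u_j)|^2\to0$.

The function $\chi=\sqrt{g'-tg''}$ is continuous, bounded and non-decreasing, with $\chi(0)=0$, and $g'(t)=t\int_t^\infty\chi^2s^{-2}\,\mathrm ds$. By shifting and mollifying we find smooth non-decreasing functions $0\le\chi_j\le\chi$ that vanish near $0$ and satisfy $\theta_j:=\sup(\chi^2-\chi_j^2)\to0$. Set
\[
\rho_j(t)=\delta_jt+t\int_t^\infty\frac{\chi_j(s)^2}{s^2}\,\mathrm ds,\qquad g_j(t)=\int_0^t\rho_j(s)\,\mathrm ds .
\]
Then $\rho_j-t\rho_j'=\chi_j^2$ and $\delta_j\le\rho_j'\le1+g''(0)$, so $\rho_j$ is a regular law. Furthermore,
\begin{equation}\label{approx}
\max\{0,g'(t)-\theta_j\}\le\rho_j(t)-\delta_jt\le g'(t).
\end{equation}
The monotone functions $\rho_j'$ converge pointwise on $[0,\infty)$ to $g''$, hence locally uniformly. The functions $\Gamma_j$ associated with $\rho_j$ converge locally uniformly to $\Gamma$.

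Let $f_j$ be the integrand built from $g_j$. Let $v_j$ minimise $\int_Gf_j(\sg(v))\,\mathrm dx$ among the admissible maps in $u_j+W^{1,2}_0(G;\R^2)$. By (F4), $v_j$ is smooth in $G$. We write $t_j$ and $Q_j$ for the quantities of Section~\ref{S2}. By minimality, \eqref{approx} and (F2),
\begin{equation}\label{energy}
\limsup_{j\to\infty}\int_Gf_j(\sg(v_j))\,\mathrm dx\le\overline F[u;\overline G].
\end{equation}
In particular $(\sg(v_j))$ is bounded in $L^1(G)$, and so is $(v_j)$ by (F1).

Minima need not be unique. The next lemma nevertheless ties $v_j$ to the given $u$. Put
\[
\mathcal B_j=f_j(\sg(u_j))-f_j(\sg(v_j))-\langle f_j'(\sg(v_j)),\sg(u_j-v_j)\rangle\ge0 .
\]

\begin{lemma}\label{L1}
We have $\int_G\mathcal B_j\,\mathrm dx\to0$. Moreover, let $M>0$ and $d_j=|\sg(u_j-v_j)|$. For large $j$,
\begin{align}
\min\{d_j,d_j^2\}&\le C\mathcal B_j\quad\text{where }t_j\le M,\label{B1}\\
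\min\{1,d_j^2\}&\le C\mathcal B_j\quad\text{where }|\e(u_j)|\le M.\label{B2}
\end{align}
\end{lemma}

\begin{proof}
Choose an open set $G\Subset G'\Subset\Omega$ with $\overline F[u;\partial G']=0$, and extend $v_j$ by $u_j$. Every subsequence has a further subsequence that converges in $L^1(G')$ to an admissible map equal to $u$ outside $\overline G$. By (F2) and the minimality of $u$,
\[
\liminf_{j\to\infty}\int_{G'}f(\sg(v_j))\ge\overline F[u;G']\ge\limsup_{j\to\infty}\int_{G'}f(\sg(u_j)).
\]
Together with \eqref{approx} and the choice of $\delta_j$, this gives
\[
\limsup_{j\to\infty}\int_G\bigl(f_j(\sg(u_j))-f_j(\sg(v_j))\bigr)\le0 .
\]
The linear term in $\mathcal B_j$ integrates to zero by the Euler--Lagrange equation. This proves the first claim.

For large $j$, the Hessian of $g_j(|\cdot|)$ is at least $\frac12g''(M+1)$ on the ball of radius $M+1$. In Taylor's formula for $\mathcal B_j$, keep only the part of the segment from $\e(v_j)$ to $\e(u_j)$ within distance $1$ of the bounded endpoint. In (H), keep the term $\frac\kappa2(\di(u_j-v_j))^2$ as well. This gives \eqref{B1} and \eqref{B2}.
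\end{proof}

\subsection{Uniform second order estimates}
The following estimate goes back to \textsc{Seregin}; see \cite{FS} and \cite[Sec.~4.4]{G}. We include the proof in the form we need.

\begin{lemma}\label{L2}
If $B_3\subset G$, then for large $j$
\[
\int_{B_2}Q_j\,\mathrm dx\le c\,m_j,\qquad m_j:=1+\int_{B_3}f_j(\sg(v_j))\,\mathrm dx .
\]
By scaling and translation, $(Q_j)$ is always bounded in $L^1_\loc(G)$.
\end{lemma}

\begin{proof}
We drop the index $j$ except in $m_j$, and integrate over $B_3$. By \eqref{approx}, \eqref{energy} and the concavity of $\rho$, we have for large $j$
\[
\int t\le cm_j,\qquad\int t\rho(t)\le2m_j,\qquad\|\tau\|_{L^2}\le c .
\]
Let $\zeta=\eta^2$, where $\eta\in C_c^\infty(B_3;[0,1])$ equals $1$ on $B_2$. By \eqref{EL} and \eqref{Qle},
\[
\int\zeta Q\le-\int\partial_l\sigma_{ih}\,\partial_lv_i\,\partial_h\zeta .
\]
In (P) we have $|\nabla v|=t$. By \eqref{pw} the right-hand side is at most $c\int\eta\sqrt{Q\,t\rho(t)}$, and the claim follows.

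In (H) and (S), adding a rigid deformation to $v$ does not change $\tau$ or $Q$. In (H) the same is true of adding a multiple of $x$, and in (S) the pressure is only determined up to a constant. We may thus assume that $\pi$ has mean zero and that $\|v\|_{L^2}\le c\|\sg(v)\|_{L^1}$. By (F3) and $\di v=2k\pi$,
\[
\|\sigma\|_{L^2}+\|\di v\|_{L^2}\le c,\qquad\|v\|_{L^2}\le cm_j .
\]
We insert $\partial_lv_i=2\sg_{il}(v)-\partial_iv_l$. In the second term we integrate by parts in $x_i$ and then in $x_l$, using that $\sigma$ is symmetric and divergence free. This yields
\begin{align*}
\int\zeta Q&\le-2\int\partial_l\sigma_{ih}\,\sg_{il}(v)\,\partial_h\zeta+\int\sigma_{ih}\bigl(\di v\,\partial_{ih}\zeta+v_l\,\partial_{ihl}\zeta\bigr)\\
&\le c\int\eta\sqrt Q\,\bigl(\sqrt{t\rho(t)}+|\di v|\bigr)+cm_j .
\end{align*}
Young's inequality concludes the proof.
\end{proof}

\subsection{Passage to the limit}

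\begin{lemma}\label{L3}
Let $D\Subset G$ be open. Suppose that, along a subsequence,
\[
|\omega(v_j)-\omega_j|+t_j\le L\quad\text{on }\partial D
\]
with constants $\omega_j$, where $\omega_j=0$ in {\rm(P)}. Then $u\in C^{1,\alpha}_\loc(D;\R^2)$ for all $\alpha<1$, and $u$ is smooth in $D$ if $f$ is smooth. Moreover $|\e(u)|\le c(1+L)$ in $D$, and \eqref{MP} holds for every open $U\Subset D$.
\end{lemma}

\begin{proof}
Subtracting rigid deformations from $v_j$, we may assume $\omega_j=0$. Proposition~\ref{P} gives $|\omega(v_j)|+\Gamma_j(t_j)\le cL$ in $D$. The $\Gamma_j$ are non-decreasing and converge to $\Gamma$, and $\Gamma(t)\ge\frac t2-c$. Hence $t_j\le c(1+L)$ in $D$ for large $j$.

By \eqref{pw} we now have $|\nabla^2v_j|^2+|\nabla\sigma_j|^2\le CQ_j$ in $D$. For $B(x,r)\Subset D$ put $E(r)=\int_{B(x,r)}Q_j$, and fix $x'\in\partial B(x,r)$. With the outer normal $\mathbf n$, \eqref{Qle} gives
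\begin{align*}
E(r)&\le\int_{\partial B(x,r)}\bigl\langle\partial_lv_j-\partial_lv_j(x'),(\partial_l\sigma_j)\mathbf n\bigr\rangle\\
&\le\int_{\partial B(x,r)}|\nabla^2v_j|\int_{\partial B(x,r)}|\nabla\sigma_j|\le CrE'(r).
\end{align*}
So $r^{-1/C}E(r)$ is non-decreasing. By Lemma~\ref{L2} and Morrey's Dirichlet growth theorem, $(\nabla v_j)$ is locally bounded in $C^{0,\alpha_0}\cap W^{1,2}$ for some $\alpha_0>0$. A subsequence converges locally uniformly in $D$ to a curl free matrix field $Z$.

By Lemma~\ref{L1} and \eqref{B1}, $\sg(u_j-v_j)\to0$ in $L^1(D)$. Thus $\nabla u-Z$ is a skew-symmetric, curl free distribution. It is therefore constant on each component of $D$, and it vanishes in (P). Hence $u$ belongs locally to $C^{1,\alpha_0}\cap W^{2,2}$ and solves the Euler--Lagrange system, and (F4) gives the asserted regularity.

Finally, let $U'$ be a component of $U$. After adding a fixed rigid deformation to $v_j$, we have $\nabla v_j\to\nabla u$ uniformly on $\overline{U'}$. Proposition~\ref{P} passes to the limit on $U'$. Since $\partial U'\subset\partial U$, \eqref{MP} follows.
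\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
Let $O\Subset\Omega$ be an open neighbourhood of $\partial U$ on which $|\sg(u)|\le M$. Choose $\varphi\in C_c^\infty(U\cup O;[0,1])$ with $\varphi=1$ on $\overline U$, and choose $G\supset\operatorname{spt}\varphi$. The set $K=\{\frac13\le\varphi\le\frac23\}$ is a compact subset of $O$. So $|\e(u_j)|\le M$ on $K$ for large $j$.

Put $w_j=\min\{(t_j-M-1)_+,1\}$. By \eqref{B2} we have $w_j\le C\mathcal B_j$ on $K$, and hence $\eta_j:=\frac1j+\int_Kw_j\to0$. Now use Lemma~\ref{L2}, the coarea formula, Fatou's lemma and Sard's theorem. They provide a regular value $\theta\in(\frac13,\frac23)$ of $\varphi$ and a subsequence such that, for $D=\{\varphi>\theta\}$,
\[
\int_{\partial D}\Bigl(Q_j+|v_j|+\frac{w_j}{\eta_j}\Bigr)\le C .
\]
The boundary $\partial D$ consists of finitely many smooth closed curves.

By \eqref{pw}, $|\nabla w_j|^2\le CQ_j$. So $(w_j)$ is bounded in $W^{1,2}(\partial D)$ and tends to zero in $L^1(\partial D)$, hence uniformly. Consequently $t_j\le M+2$ on $\partial D$ for large $j$, and \eqref{pw} gives $\int_{\partial D}|\nabla^2v_j|^2\le C$.

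On each boundary curve, $v_j$ and $\nabla v_j$ therefore differ by at most $C$ from an affine map and its gradient. These affine maps are bounded in $L^1$ of the curve. As the curve is not contained in a line, their coefficients are bounded. Hence $|\nabla v_j|\le C$ on $\partial D$. Since $U\Subset D$, Lemma~\ref{L3} completes the proof. \qed

\subsection{Proof of Theorem~\ref{T2}}
By translation and the scaling $u\mapsto u(r\,\cdot)/r$, we may assume $x_0=0$ and $r=1$. Take $G=B_3$. By \eqref{energy}, Lemma~\ref{L2} and Fatou's lemma, there are a radius $r_*\in(1,2)$ and a subsequence such that, for $D=B_{r_*}$,
\begin{equation}\label{circle}
\int_{\partial D}(1+t_j+Q_j)\le cm .
\end{equation}

Let $\Psi(t)=\int_0^t\sqrt{sg''(s)}\,\mathrm ds$, and define $\Psi_j$ in the same way with $\rho_j'$. Then $\Psi(t)\le\sqrt\ell\,t$, and $\Psi_j\to\Psi$ locally uniformly. By \eqref{pw} and \eqref{circle},
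\[
\int_{\partial D}|\nabla\Psi_j(t_j)|\le\int_{\partial D}\sqrt{t_jQ_j}\le cm,\qquad\min_{\partial D}t_j\le cm .
\]
Hence $\Psi_j(t_j)\le c_0m$ on $\partial D$ for large $j$, with $c_0=c_0(g,k)$. Condition \eqref{crit} says that $\Psi$ is unbounded. So, for large $j$,
\[
t_j\le M:=\Psi^{-1}(c_0m+1)\qquad\text{on }\partial D .
\]

In (P) this also bounds $|\omega(v_j)|\le\sqrt2\,t_j$. In (H) and (S), let $\omega_j$ be any value of $\omega(v_j)$ on $\partial D$. By \eqref{pw} and \eqref{circle}, we have on $\partial D$
\[
|\omega(v_j)-\omega_j|\le c\int_{\partial D}\sqrt{\frac{Q_j}{\rho_j'(t_j)}}\le cm\,\max_{0\le t\le M}\bigl((1+t)g''(t)\bigr)^{-1/2}
\]
for large $j$. Lemma~\ref{L3} applies and proves the regularity of $u$ in $B_1$.

If \eqref{ell} holds, we may take $L=cM+cm(1+M)^{(a-1)/2}$ in that lemma. For $a<3$ we have $\Psi(t)\ge c^{-1}t^{(3-a)/2}-c$, so $M$ and $L$ are at most $cm^{2/(3-a)}$. For $a=3$ we have $\Psi(t)\ge c^{-1}\log(1+t)-c$, so $M$ and $L$ are at most $\exp(cm)$. This is \eqref{Finn}. \qed

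\subsection{Implications for the singular set}
When \eqref{crit} fails, the maximum principle still excludes small singular sets.

\begin{corollary}\label{C1}
Assume only \eqref{G}, and let $u$ be a local generalised minimiser.
\begin{itemize}
\item[(a)] The closure of every connected component of $\Sigma_u$ meets $\partial\Omega$.
\item[(b)] If $x\in\Sigma_u$ and $B(x,r)\subset\Omega$, then $\mathscr H^1(\Sigma_u\cap B(x,r))\ge r$.
\end{itemize}
\end{corollary}

\begin{proof}
If (a) fails, the locally compact space $\Sigma_u$ has a compact component. That component lies in a compact, relatively open subset of $\Sigma_u$. So there is an open $U\Subset\Omega$ which meets $\Sigma_u$ and satisfies $\partial U\cap\Sigma_u=\emptyset$. This contradicts Theorem~\ref{T1}.

For the same reason, $\Sigma_u$ meets $\partial B(x,s)$ for every $0<s<r$. The distance to $x$ is $1$-Lipschitz, and (b) follows.
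\end{proof}

\section{Interior jumps and the proof of Theorem~\ref{T3}}\label{S6}

Fix $a>3$, put $\nu=2/(a-1)\in(0,1)$, and denote the coordinates by $(x,y)$. For $g=g_a$, the constitutive relation between $\e$ and $\tau$ holds if
\begin{equation}\label{const}
\e=\gamma\tau\quad\text{and}\quad|\tau|^2=1-\gamma^{1-a}\qquad\text{for some }\gamma>0 .
\end{equation}
We construct a solution for $y>0$ with $\gamma=y^{-\nu}\Lambda$, where $\Lambda$ is close to $1$. Its strain is integrable precisely because $a>3$. Its stress reaches the yield surface on $\{y=0\}$, which allows us to insert a jump there.

The unknowns will be analytic in $x$, $y$ and $w=y^\nu$. On such functions $y\partial_y$ acts as
\[
\mathcal D=y\partial_y+\nu w\partial_w .
\]
The following lemma is proved in the appendix.

\begin{lemma}\label{L4}
Let $V^0\in\R^4$, and let $H_1,\dots,H_4$ be real analytic functions of $(y,w,V)$ near $(0,0,V^0)$. Then there is an analytic map $V(x,y,w)$ near the origin, with values in any prescribed neighbourhood of $V^0$, such that
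\begin{equation}\label{CK}
\begin{aligned}
\partial_xV_1&=(\mathcal D+1-\nu)H_1,&\qquad(\mathcal D+1-\nu)V_3&=y\,\partial_xH_3,\\
\partial_xV_2&=(\mathcal D+2)H_2,&(\mathcal D+1)V_4&=y\,\partial_xH_4 .
\end{aligned}
\end{equation}
Here $H_i$ stands for the composition $H_i(y,w,V(x,y,w))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T3}]
\emph{Step 1. The ansatz for {\rm(H)} and {\rm(S)}.} Let $V^0=(2,0,0,0)$. By the implicit function theorem, the equations
\[
V_1+yV_3=2\Lambda(1-y^2T),\qquad2T-y^2T^2=\Lambda^{1-a}+\tfrac14(V_2-V_4)^2
\]
define analytic functions $\Lambda,T$ of $(y,V)$, equal to $1$ and $\frac12$ at $(0,V^0)$. Put
\begin{align*}
H_1&=\tfrac12kw(V_2+V_4)+\tfrac12\Lambda(V_2-V_4),&H_2&=T,\\
H_3&=\tfrac12kw(V_2+V_4)-\tfrac12\Lambda(V_2-V_4),&H_4&=yT,
\end{align*}
and
\[
Z=\frac{y^{-\nu}}{\sqrt2}\begin{pmatrix}yH_1&V_1\\yV_3&yH_3\end{pmatrix},\qquad
\sigma=\frac1{\sqrt2}\begin{pmatrix}yV_2&1-y^2T\\1-y^2T&yV_4\end{pmatrix}.
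\]
For $w=y^\nu$ we have $\operatorname{tr}Z=k\operatorname{tr}\sigma$. The two defining equations for $\Lambda$ and $T$ give \eqref{const} for $\tau=\sigma^D$ and the symmetric trace-free part $\e$ of $Z$.

\emph{Step 2. The ansatz for {\rm(P)}.} Let $V^0=(1,0,0,0)$, and define $\Lambda,T$ in the same way by
\[
V_1=\Lambda(1-y^2T),\qquad2T-y^2T^2=\Lambda^{1-a}+(V_3/\Lambda)^2+\tfrac12(V_2-V_4)^2 .
\]
Put $H_1=H_3=\frac12\Lambda(V_2-V_4)$, $H_2=T$, $H_4=V_3/\Lambda$, and
\[
Z=y^{-\nu}\begin{pmatrix}yV_3&yH_3\\yH_1&V_1\end{pmatrix},\qquad
\sigma=\begin{pmatrix}yH_4&-yV_4\\yV_2&1-y^2T\end{pmatrix}.
\]
Then $Z$ is symmetric, and \eqref{const} holds for $\e=Z$ and the symmetric part $\tau$ of $\sigma$.

\emph{Step 3. Reflection.} In either case take $V$ from Lemma~\ref{L4} and set $w=y^\nu$. The first row of \eqref{CK} says that $Z$ is curl free for $y>0$. The second row says that $\di\sigma=0$ there. So $Z=\nabla u$ on the upper half of a small square $\Omega$ centred at the origin.

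We have $|\partial_yu|\le Cy^{-\nu}$ and $|\partial_xu|\le Cy^{1-\nu}$. Hence $u$ is bounded and of class $W^{1,1}$ in the upper half, and its trace on $\{y=0\}$ is constant. We normalise this trace to be $\mathbf b=e_1$ in (H) and (S), and $\mathbf b=e_2$ in (P).

Let $N=\operatorname{diag}(1,-1)$. For points $X$ in the lower half of $\Omega$ define
\[
u(X)=\mp Nu(NX),\qquad\sigma(X)=\mp N\sigma(NX)N,
\]
with the upper sign in (H) and (S) and the lower sign in (P). This preserves the constitutive relation and \eqref{EL} off the axis. The field $\sigma$ is continuous across the axis, where
\[
\sigma=\tau=\frac{\mathbf b\odot e_2}{|\mathbf b\odot e_2|},\qquad\mathbf b\odot e_2:=\tfrac12(\mathbf b\otimes e_2+e_2\otimes\mathbf b).
\]
Thus $\di\sigma=0$ in all of $\Omega$. The map $u$ jumps by $2\mathbf b$, and
\[
\E^su=2\,\mathbf b\odot e_2\;\mathscr H^1|_{\{y=0\}} .
\]
The jump is tangential in (H) and (S), and normal in (P). Hence $u$ is admissible.

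\emph{Step 4. Minimality.} Let $\tilde u$ be admissible with $\operatorname{spt}(\tilde u-u)\Subset U\Subset\Omega$. By convexity and the side condition,
\[
f(\mathscr E\tilde u)-f(\mathscr Eu)\ge\langle\sigma,\mathscr E\tilde u-\mathscr Eu\rangle\qquad\text{a.e.}
\]
Since $|\tau|\le1=\ell$, we also have $|\E^s\tilde u|\ge\langle\tau,\E^s\tilde u\rangle=\langle\sigma,\E^s\tilde u\rangle$ as measures, with equality for $u$. Therefore
\[
\overline F[\tilde u;U]-\overline F[u;U]\ge\int_U\langle\sigma,\mathrm d\E(\tilde u-u)\rangle .
\]
In (H) and (S) the field $\sigma$ is symmetric, and in (P) the measure $\E(\tilde u-u)$ is the full gradient. As $\sigma$ is continuous and divergence free, mollifying $\tilde u-u$ shows that the last integral vanishes.
\end{proof}

\section{Appendix: Proof of Lemma~\ref{L4}}

System \eqref{CK} is a singular Goursat problem. We use the classical method of majorants in its Banach algebra form; compare \cite{Wagschal}. For power series in $(x,y,w)$, write $h\ll\tilde h$ if each coefficient of $h$ is bounded in modulus by the corresponding coefficient of $\tilde h$. The series
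\[
\phi(\xi)=\frac1{16}\sum_{n\ge0}\frac{\xi^n}{(n+1)^2}
\]
satisfies $\phi^2\ll\phi$ and $\xi\phi\ll4\phi$.

For $0<r<1$ put $\xi=x/r+(y+w)/r^2$, and let $\|h\|$ be the least $C$ with $h\ll C\phi(\xi)$. The series of finite norm form a Banach algebra $\mathcal A_r$, and they converge near the origin. We have $\|1\|=16$ and $\|y\|,\|w\|\le64r^2$.

Fix $b>0$ and let $\|h\|\le1$. Then $\mathcal Dh\ll r^{-2}(y+w)\phi'(\xi)$, so
\[
\int_0^x(\mathcal D+b)h\,\mathrm dx\ll\Bigl(\frac{y+w}r+bx\Bigr)\phi(\xi)\ll4(1+b)\,r\,\phi(\xi).
\]
On the monomial $x^iy^{j+1}w^l$, the operator $(\mathcal D+b)^{-1}$ is multiplication by a positive number not exceeding $1/(j+1)$. Hence
\[
(\mathcal D+b)^{-1}(y\,\partial_xh)\ll\int_0^y\frac1r\,\phi'(\xi)\,\mathrm dy\ll r\,\phi(\xi).
\]
So both operators have norm $O(r)$ on $\mathcal A_r$.

Integrate the two left-hand equations of \eqref{CK} in $x$ with initial values $V_1^0,V_2^0$. Solve the two right-hand equations by applying $(\mathcal D+1-\nu)^{-1}$ and $(\mathcal D+1)^{-1}$. We carry this out under the normalisation $V_3^0=V_4^0=0$, which is to be understood as part of the hypothesis of the lemma: it is forced by \eqref{CK} at the origin, and it holds in both applications. The system then takes the form
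\[
V=V^0+\mathcal K\,H(y,w,V),\qquad\|\mathcal K\|\le Cr .
\]

Expand $H$ in its Taylor series at $(0,0,V^0)$. For small $\delta>0$, the map $V\mapsto H(y,w,V)$ is then bounded and Lipschitz on the ball $\{\|V-V^0\|\le\delta\}$ of $\mathcal A_r^4$, uniformly for small $r$. If $r$ is small enough, the right-hand side above is a contraction of this ball. Its fixed point solves \eqref{CK}. Since $\phi(1)<1$, each component of the fixed point differs from that of $V^0$ by at most $\delta$ near the origin. \qed

\end{document}
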